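\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Qb}{\overline{Q}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ltens}{\otimes^{L}_{A}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}
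\DeclareMathOperator{\wgld}{wgld}

\begin{document}

\title{A Structure Theorem and a Syzygy Theorem for $\D^{\infty}$-Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the sheaf $\D^{\infty}$ of differential operators of
infinite order on a complex manifold of dimension $n\geq1$ has finite
weak global dimension, and that this dimension lies between $2n+1$ and
$3n+2$. We also show that its stalks, which fail the Ore condition, have
a unique division ring of fractions, obtained by inverting only the
operators with constant coefficients in one variable. This gives a notion
of rank for perfect complexes of $\D^{\infty}$-modules and a structure
theorem: the complexes of rank zero are exactly those which are built
locally, by shifts, cones and direct summands, from a system
$p(\partial_1)u=\dots=p(\partial_n)u=0$ with constant coefficients. Every
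non-zero equation is of this kind at every point. The main difficulty is
to show that the asymptotic rank of a matrix of operators of infinite
order is an integer. We deduce this from a lower bound for products in
the Weyl algebra.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

On a complex manifold $X$ of dimension $n\geq1$, the continuous local
operators on holomorphic functions form Sato's sheaf $\D_X^{\infty}$ of
differential operators of infinite order. It is faithfully flat over
$\D_X$ \cite{SKK73}, holonomic systems become regular over it \cite{KK81},
and its perfect complexes include systems which characterize theta
functions (see \cite{SKK83} and, for a recent account, \cite{Kapranov}).
Prosmans and Schneiders \cite{PS} showed that any perfect complex $\M$ of
$\D_X^{\infty}$-modules is determined by its holomorphic solutions:
$$
\M\simeq R\mathcal{H}om(\mathcal{S}ol(\M),\O_X),
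$$
provided that $\O_X$ and $\mathcal{S}ol(\M)$ are given values in
ind-Banach spaces. Their theorem leaves two questions open. Which modules
are perfect, and what do perfect complexes look like?

For $\D_X$, such questions are handled with the filtration by the order.
It shows that the stalks are noetherian domains, so that they have
division rings of fractions, and that their global dimension is $n$
\cite{Kashiwara95,Bjork}. Finiteness theorems for the homological
dimension are also known for $p$-adic rings of operators of infinite order
\cite{NootHuyghe,Bode}, which are approximated by noetherian Banach
algebras. Neither method applies to $\D_X^{\infty}$. There is no principal
symbol, and no complex Banach algebra contains elements with
$[\partial,x]=1$. As far as we know, no bound for its homological
dimension was available, even for $n=1$.

We shall prove three results on the stalk $A$ of $\D_X^{\infty}$ at a
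point. The first is a syzygy theorem (Theorem~\ref{thm:syzygy}): the weak
global dimension of $A$ satisfies
$$
2n+1\leq\wgld A\leq 3n+2 .
$$
This concerns all modules and the ordinary tensor product; no topology is
involved. It follows that a module with a finite free presentation of
length $3n+3$ is perfect. We do not determine the exact value of
$\wgld A$.

The second (Theorem~\ref{thm:fractions}) is that the ring $\F$ obtained
from $A$ by formally inverting the non-zero operators $p(\partial_1)$ with
constant coefficients is a division ring containing $A$, and that
$$
\F\ltens\F\simeq\F .
$$
This is not a classical ring of fractions, since $A$ is not an Ore ring.

The third is a structure theorem (Theorem~\ref{thm:structure}). A perfect
complex $M$ satisfies $\F\ltens M=0$ if and only if it is obtained by
finitely many shifts, cones and direct summands from a single module
$$
M_p=A\big/\big(Ap(\partial_1)+\dots+Ap(\partial_n)\big),\qquad p\neq0 .
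$$
Modulo such complexes, any perfect complex is a sum of shifted copies of
$A$. The theorem applies to $A/AP$ for any $P\neq0$. It may be compared
with the structure theorem of \cite{SKK73}, which reduces a system of
finite order to partial de Rham systems, microlocally and at generic
points of the characteristic variety. Ours allows cones, but it holds at
every point, without microlocalization, and for systems of infinite order.

Let us fix some notation. For $x\in\C^n$ we set $|x|=\max_j|x_j|$, while
$|\alpha|$ is the length of a multi-index. A bound by $e^{o(t)}$ means a
bound by $C_\epsilon e^{\epsilon t}$ for every $\epsilon>0$. In local
coordinates, $A$ is the ring of series
$P=\sum c_{\alpha\beta}\,x^\alpha\partial^\beta/\beta!$ such that, for
some $\rho>0$ and every $\epsilon>0$,
\begin{equation}\label{eq:A}
|c_{\alpha\beta}|\leq C_\epsilon\,\rho^{-|\alpha|}\epsilon^{|\beta|}.
\end{equation}
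Equivalently, the symbol $P(x,\xi)=e^{-\xi\cdot x}P(e^{\xi\cdot x})$ is
holomorphic for $x$ near $0$ and $\xi\in\C^n$, and bounded by
$e^{o(|\xi|)}$. Entire functions with such a bound are called
infra-exponential. The finite sums form the Weyl algebra; for these,
$\deg P$ and $\ord P$ are the largest $|\alpha|$ and the largest $|\beta|$
which occur. Modules are left modules and Hilbert spaces are separable.

The paper is organized as follows.

Section~1 collects elementary estimates. In Section~2 we introduce a large
module $Q$ of vector-valued holomorphic functions indexed by frequencies,
and its submodule $Q_s$ of small elements. These can be approximated
within $e^{-N}$ by using $o(N^n)$ scalar functions, whereas about $N^n$
are needed in general. We relate $Q_s$ to the modules $M_p$ and we resolve
$A$ by direct summands of $Q$. The tools are classical interpolation
\cite{BT} and a Dolbeault complex in the frequency variable, in the spirit
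of Ehrenpreis \cite{Ehrenpreis}.

In Section~3 we bound the norm of a product in the Weyl algebra from
below. For commuting variables, bounds of this kind follow from an
identity of Tr\`eves \cite{Treves}, Newman--Shapiro \cite{NS} and Reznick
\cite{Reznick}. We observe that, for a suitable Gaussian weight, the
identity survives in the regular representation of the Weyl algebra.

Section~4 is the core of the paper. We prove that a Schur complement of a
matrix over $A$ acts on $Q/Q_s$ either bijectively or as zero.

In Section~5 we deduce that $Q/Q_s$ is a vector space over a division ring
generated by $A$. The passage from integrality of ranks to a division ring
is modelled on Linnell's work on group algebras \cite{Linnell} and uses
Cohn's rational closure \cite{Cohn}. The structure theorem then follows
from Neeman's localization theorem \cite{Neeman}.

The last section contains the syzygy theorem. A Koszul complex of the kind
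used by Taylor \cite{Taylor} for topological algebras resolves any
finitely generated ideal by modules which are free in a topological sense.
The preceding sections show that these have finite flat dimension in the
algebraic sense. The lower bound comes from a cellular complex of modules
of exponentials, suggested by the approximation of sheaves by iterated
cones in symplectic topology (cf.~\cite{GV}).

\section{Some estimates for operators of infinite order}

For a power series $u=\sum u_\alpha x^\alpha$ with coefficients in a
Hilbert space $H$, we set $|u|_r^2=\sum|u_\alpha|^2r^{2|\alpha|}$. This is
the $L^2$ norm on the torus of radius $r$. The scalar series of finite
norm form a Hilbert space $O_r$, and the $H$-valued ones form the Hilbert
tensor product $O_r\otimes H$. We denote by $V_N$ the space of polynomials
of degree at most $N$, by $\nu_N\sim N^n/n!$ its dimension and by $\pi_N$
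the truncation at degree $N$. For $P\in A$ and $a\in\C^n$, we set
$P^a=e^{-a\cdot x}Pe^{a\cdot x}$ and
$$
\norm{P}_r=\sum|c_{\alpha\beta}|\,r^{|\alpha|-|\beta|},\qquad
\norm{P}_r^+=\sum|c_{\alpha\beta}|\,r^{|\alpha|-|\beta|}\,
2^{|\alpha|+|\beta|}.
$$
Both sums are finite if $r\leq\rho/4$, and radii are always taken that
small for the operators under consideration. The norm of a matrix is the
sum of the norms of its entries.

\begin{definition}
A sequence $(T_N)$ of matrices of fixed size over the Weyl algebra,
indexed by an infinite set of positive integers, is \emph{admissible} if
$\deg T_N=O(N)$ and $\ord T_N=o(N)$.
\end{definition}

\begin{lemma}\label{lem:basic}
Let $P$ be a matrix over $A$.
\begin{itemize}
\item[(a)] We have $|Pu|_r\leq\norm P_r|u|_{2r}$. Hence
$|Pu|_r\leq2^N\norm P_r|u|_r$ if $\deg u\leq N$. If $P$ has order at most
$m$, the factor $2^N$ may be replaced by $\binom{N+m}{m}$.
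\item[(b)] We have $\norm{TP}_r\leq2^{\ord T}\norm T_r\norm P^+_r$ for any
matrix $T$ over the Weyl algebra. For admissible sequences,
$\norm{T_NS_N}_r\leq e^{o(N)}\norm{T_N}_r\norm{S_N}_r$.
\item[(c)] We have $\norm{P^a}_r\leq e^{nr|a|}\norm P_r$ and
$\norm{P^a}_r\leq e^{o(|a|)}$.
\item[(d)] There are integers $m_N=o(N)$ such that the sum $P^{(N)}$ of
the terms of $P$ of order at most $m_N$ satisfies
$\norm{P-P^{(N)}}_r^+=O(e^{-KN})$ for all $K$ and $r$. On polynomials of
degree at most $N$, we have $|P^au|_r\leq e^{o(N)}|u|_r$ uniformly for
$|a|\leq N$.
\item[(e)] Let $K,\epsilon>0$. For every sufficiently small $r$, there is
an admissible sequence $(P_N)_{N\geq1}$ with $\deg P_N\leq\epsilon N$ and
$\norm{P-P_N}_r^+\leq e^{-KN}$ for large $N$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from
$\partial^\beta x^\gamma/\beta!=\binom\gamma\beta x^{\gamma-\beta}$. For
(b), we use
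\begin{equation}\label{eq:leibniz}
\frac{\partial^\beta}{\beta!}\,x^{\alpha'}\frac{\partial^{\beta'}}{\beta'!}
=\sum_k\binom{\alpha'}{k}\binom{\beta+\beta'-k}{\beta-k}\,
x^{\alpha'-k}\frac{\partial^{\beta+\beta'-k}}{(\beta+\beta'-k)!}.
\end{equation}
The coefficients have sum at most $\binom{\alpha'+\beta'+\beta}{\beta}$.
This is at most $2^{|\alpha'|+|\beta'|+|\beta|}$, and it is $e^{o(N)}$ in
the admissible case. Part (c) holds because $P^a$ has coefficients
$\sum_\gamma c_{\alpha,\beta+\gamma}a^\gamma/\gamma!$. For fixed
$\theta,s,K>0$, \eqref{eq:A} gives
$$
\sum_{|\beta|>\theta N}|c_{\alpha\beta}|(\rho/2)^{|\alpha|}s^{|\beta|}
\leq e^{-KN}
$$
for large $N$. A diagonal argument gives the first assertion of (d), and
the second follows by (a) and (c). For (e), we remove from $P^{(N)}$ the
terms with $|\alpha|>\epsilon N$, which contribute
$O((4r/\rho)^{\epsilon N})$.
\end{proof}

\begin{lemma}\label{lem:factors}
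Let $w\geq0$ be a function on $[1,+\infty[$ with $w(t)\leq e^{o(t)}$.
There are integers $m(t)\geq0$ with $m(t)=O(t)$ such that
$\sup_{t\geq1}w(t)(2s/t)^{m(t)}\leq e^{o(s)}$ for $s\geq0$.
\end{lemma}

\begin{proof}
Take $m(t)=\lceil\log^+w(t)\rceil$, which is $o(t)$. The expression is at
most $(2es/t)^{m(t)}\leq e^{2sm(t)/t}$. It is thus at most
$e^{\epsilon s}$ for $t\geq t_\epsilon$, and bounded by a polynomial in
$s$ for $t\leq t_\epsilon$.
\end{proof}

\section{Modules of exponential families}

\begin{definition}
A family $b=(b_i)$ of points of $\C^n$ is \emph{sparse} if the number of
indices with $|b_i|\leq R$ is finite and is $o(R^n)$. We then denote by
$E(b)$ the space of families $(f_i)$ of power series such that, for some
$r>0$,
$$
|e^{-b_i\cdot x}f_i|_r\leq e^{o(|b_i|)}.
$$
\end{definition}

By Lemma~\ref{lem:basic}(a) and (c), $A$ acts termwise on $E(b)$. This
module does not change if each $b_i$ is moved by $o(|b_i|)$, and a
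subfamily gives a direct summand.

\begin{proposition}\label{prp:interp}
Let $b$ be a sparse family. There is an infra-exponential function $p$ on
$\C$, with infinitely many zeros $\lambda$, all simple and satisfying
$|p'(\lambda)|^{-1}\leq e^{o(|\lambda|)}$, such that:
\begin{itemize}
\item[(a)] the set $\Lambda=p^{-1}(0)^n$ is sparse, and
$P\mapsto(Pe^{\lambda\cdot x})_{\lambda\in\Lambda}$ induces an isomorphism
$M_p\simeq E(\Lambda)$;
\item[(b)] the Koszul complex of the right multiplications by
$p(\partial_1),\dots,p(\partial_n)$ on $A$ is a resolution of $M_p$;
\item[(c)] there is an injection $i\mapsto\lambda_i\in\Lambda$ with
$|\lambda_i-b_i|=o(|b_i|)$.
\end{itemize}
In particular, $E(b)$ is a direct summand of $M_p$. It is cyclic and
perfect, of projective dimension at most $n$.
\end{proposition}

\begin{proof}
Choose a non-increasing function $\epsilon(R)$ tending to $0$ such that
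$$
1+\#\{i:|b_i|\leq R\}^{1/n}\leq R\epsilon(R)\qquad(R\geq1).
$$
The integers $s_k=\lceil2^{k/2}\epsilon(2^{k-1})^{1/4}\rceil$ tend to
infinity and $s_k^2=o(2^k)$. Set
$$
p(\zeta)=\prod_{k\geq1}\prod_{l=0}^{s_k-1}
\big(1-(\zeta/\rho_{kl})^{s_k}\big),\qquad\rho_{kl}=2^k(1+l/s_k).
$$
In the factors with $2^k>2|\zeta|$, the numbers $|\zeta/\rho_{kl}|^{s_k}$
are at most $1/2$ and have sum at most $1$. So the product of these
factors has modulus between $e^{-2}$ and $e$. The other factors contribute
at most $\sum s_k^2\log(4|\zeta|/2^k)=o(|\zeta|)$ to $\log|p(\zeta)|$.
Hence $p$ is infra-exponential, and it has $o(R)$ zeros of modulus at most
$R$.

The radii $\rho_{kl}$ are separated by some $c>0$. There are
$O(|\zeta|^{1/2})$ factors with $2^k\leq2|\zeta|$, and each has modulus at
least $|1-|\zeta|/\rho_{kl}|$. This is at least $c/(8|\zeta|)$ if
$|\zeta|$ is at distance at least $c/2$ from $\rho_{kl}$. It follows that
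$|p(\zeta)|^{-1}\leq e^{o(|\zeta|)}$ on the circles midway between two
consecutive radii, and that $|p'(\lambda)|^{-1}\leq e^{o(|\lambda|)}$ at
the zeros.

Consider functions with values in a Banach space. By the maximum
principle, an infra-exponential function vanishing on $p^{-1}(0)$ is $p$
times an infra-exponential function. Any values $v_\lambda$ bounded by
$e^{o(|\lambda|)}$ are interpolated by the infra-exponential function
$$
\sum_\lambda v_\lambda\,\frac{p(\zeta)}{p'(\lambda)(\zeta-\lambda)}\,
(\zeta/\lambda)^{m(|\lambda|)},
$$
where $m$ is given by Lemma~\ref{lem:factors} for
$w(t)=t^2\max_{|\lambda|=t}|v_\lambda/p'(\lambda)|$.

Let $A_j$ be the space of symbols defined as for $A$, but with
$\xi_1,\dots,\xi_j$ ranging over $p^{-1}(0)$. Any bound $e^{o(|\xi|)}$ is
dominated by a product of such bounds in the separate variables. So we may
absorb all variables but $\xi_j$ in a Banach space with a weighted
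supremum norm, and we get exact sequences
$$
0\to A_{j-1}\xrightarrow{p(\xi_j)}A_{j-1}\to A_j\to0 .
$$
Since $A_0=A$ and $A_n\simeq E(\Lambda)$, this proves (a) and (b).

Finally, order the $b_i$ by increasing modulus and let $\lambda_i$ be a
point of $\Lambda$ nearest to $b_i$ among those not yet chosen. Fix
$0<\theta<1$. For large $R$, a disc of radius $\theta R$ whose center has
modulus at most $R$ contains at least $c_\theta s_k^2$ zeros of $p$, for
some $k$ with $\theta R/8\leq2^k\leq2R$. This number is at least
$c'_\theta R\epsilon(R)^{1/2}$, which exceeds $R\epsilon(R)$ for large
$R$. Hence $|\lambda_i-b_i|\leq\theta|b_i|$ for large $i$.
\end{proof}

\begin{remark}
The ring $A$ is not an Ore ring. Indeed, write
$\Lambda=\{\lambda_\alpha:\alpha\in\N^n\}$. By (a), there is $P\in A$ with
$Pe^{\lambda_\alpha\cdot x}=e^{-|\lambda_\alpha|}x^\alpha$ for all
$\alpha$. If $SP=Tp(\partial_1)$, then $S$ kills every monomial, so that
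$S=0$.
\end{remark}

\begin{definition}
We denote by $Q$ the $A$-module of families $g=(g_a)$ of power series with
coefficients in $l^2$, indexed by the lattice $(\Z+i\Z)^n$, such that for
some $r>0$
$$
|e^{-a\cdot x}g_a|_r\leq e^{o(|a|)} .
$$
We say that $g$ is \emph{small} if, for some $r>0$, there are subspaces
$Z_N\subset O_r$ of dimension $o(N^n)$ such that, for large $N$,
$$
\dist_r(g_a,Z_N\otimes l^2)\leq e^{-N}\qquad(|a|\leq N).
$$
The small elements form a submodule $Q_s$, and we set $\Qb=Q/Q_s$.
\end{definition}

In this definition we may decrease $r$. By reindexing, we may also replace
$e^{-N}$ by $e^{-KN}$ for any $K\geq1$. Note that $\Qb\neq0$. Indeed, if
$(e_\alpha)$ is orthonormal, the tensor $g_0=\sum x^\alpha e_\alpha$ has
singular values $r^{|\alpha|}$, and at least $c_rN^n$ of them exceed
$e^{-N}$.

\begin{proposition}\label{prp:small}
Any finite subset of $Q_s$ is contained in a submodule of $Q$ which is
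isomorphic to $E(b)$ for some sparse family $b$.
\end{proposition}

\begin{proof}
Let $g^1,\dots,g^q$ be small. Choose $r$ and $Z_N$ which work for all of
them and for all $N\geq1$. Cut the lattice into the shells
$2^{k-1}<|a|\leq2^k$, with the origin added to the shell $k=0$. Cut the
$k$-th shell into $n_k$ cells of diameter $o(2^k)$, where $n_k$ grows so
slowly that $n_k\dim Z_{2^{k+3}}=o(2^{kn})$.

For a cell $c$ in the shell $k=k(c)$, set $H_c=\bigoplus_{a\in c}l^2$ and
view $(g^i_a)_{i\leq q,\,a\in c}$ as an element $g_c$ of
$O_r^q\otimes H_c$. By smallness, there is a subspace $F_c\subset H_c$ of
dimension at most $q\dim Z_{2^{k+3}}$ such that the component $g_c'$ of
$g_c$ along $F_c^\perp$ has norm $O(e^{-7\cdot2^k})$. Consider
$$
G=\big(e^{2^{k(c)}}g'_c\big)_c\in O_r^q\otimes\bigoplus_cF_c^\perp .
$$
This tensor is within $O(e^{-N})$ of $Z_{4N}^q\otimes\bigoplus F_c^\perp$:
we use smallness for the cells with $2^{k(c)}\leq N$ and the bound on
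$g'_c$ for the others. Write its Schmidt expansion as
$G=\sum\sigma_ju_j\otimes e_j$, with $\sigma_j>0$ and $(u_j)$, $(e_j)$
orthonormal. Only $o(N^n)$ of the $\sigma_j$ exceed $e^{-N}$.

Let $b$ consist of points $b_j$ with $|b_j|=\log^+(1/\sigma_j)$ and, for
each cell $c$, of a point of $c$ repeated $\dim F_c$ times. This family is
sparse. Let $(e_{cl})_l$ be an orthonormal basis of $F_c$ and let
$e_{j,c}$ be the component of $e_j$ in $F_c^\perp$. We define a map
$E(b)\to Q$ by
$$
\big((f_{cl}),(f_j)\big)\mapsto
\Big(\sum_lf_{cl}\,e_{cl}
+e^{-2^{k(c)}}\sum_j\sigma_j^{1/2}f_j\,e_{j,c}\Big)_c .
$$
For small $r'$ we have $|f_j|_{r'}=O(\sigma_j^{-1/4})$, and
$\sum\sigma_j^{1/2}$ converges. Hence the map is well defined and
$A$-linear. It is injective because the $e_{cl}$ and the $e_j$ form an
orthonormal system. Finally, $g^i$ is the image of the element given by
$f_{cl}=\langle g^i_c,e_{cl}\rangle$ and $f_j=\sigma_j^{1/2}u_j^i$, which
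belongs to $E(b)$.
\end{proof}

For a Hilbert space $H$, we denote by $A(H)$ the space of $H$-valued
symbols $f(x,\xi)$, holomorphic for $x$ near $0$ and $\xi\in\C^n$, and
bounded by $e^{o(|\xi|)}$. The ring $A$ acts on it through its action on
$e^{\xi\cdot x}f$ in the variable $x$. Thus $A(\C)=A$.

\begin{proposition}\label{prp:dolbeault}
There is an exact sequence of $A$-modules
$$
0\to A(H)\to L^0\to\dots\to L^n\to0
$$
in which each $L^j$ is a finite direct sum of direct summands of $Q$.
\end{proposition}

\begin{proof}
We may assume $H\neq0$. For $J\subset\{1,\dots,n\}$, let $W_J$ be the
Hilbert tensor product of $H$, of the spaces $L^2(\C)$ in the variables
$\xi_j$, $j\in J$, and of the Sobolev spaces $W^{1,2}(\C)$ in the other
variables. It is isomorphic to $l^2$. Choose a real test function $\chi$
whose lattice translates $\chi_a$ satisfy $\sum\chi_a^2=1$. Let $L_J$ be
the space of functions $f(x,\xi)$ such that, for some $r$, the norm of
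$\chi_af$ in $O_r\otimes W_J$ is bounded by $e^{o(|a|)}$. We let $A$ act
as on $A(H)$. The $A$-linear maps
$$
f\mapsto(\chi_ae^{\xi\cdot x}f)_a,\qquad
(g_a)\mapsto e^{-\xi\cdot x}\sum\chi_ag_a
$$
exhibit $L_J$ as a direct summand of $Q$. The operator
$\overline\partial_\xi$ makes the modules $L^j=\bigoplus_{\#J=j}L_J$ into
a complex of $A$-modules whose kernel in degree $0$ is $A(H)$.

For exactness, it suffices to show that
$\partial/\partial\overline\xi_j$ is surjective between the subspaces of
functions holomorphic in $\xi_1,\dots,\xi_{j-1}$. As before, we absorb the
other variables in a weighted Hilbert space. We are reduced to a
vector-valued function $f=\sum f_a$ of one variable $\zeta$, where $f_a$
is supported in the unit square centered at $a$ and has $L^2$ norm
$\norm{f_a}\leq e^{o(|a|)}$. Set
$$
u=\sum_a\zeta^{m_a}\Big(\frac1{\pi\zeta}*(\zeta^{-m_a}f_a)\Big).
$$
Here $m_a=0$ for $|a|\leq4$, and otherwise $m_a=m(|a|)$ is given by
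Lemma~\ref{lem:factors} for $w(t)=t^4\max_{|a|=t}\norm{f_a}$. For $|a|>4$,
the $W^{1,2}$ norm of the $a$-th term on the unit disc centered at $\zeta$
is at most
$$
C(1+m_a)\norm{f_a}\big(2(|\zeta|+2)/|a|\big)^{m_a}
\leq|a|^{-3}e^{o(|\zeta|)} .
$$
Hence $u$ has the required growth, and
$\partial u/\partial\overline\zeta=f$.
\end{proof}

\section{A lower bound for products in the Weyl algebra}

\begin{proposition}\label{prp:product}
For any $\eta>0$, there is a constant $C_\eta$, depending only on $\eta$
and $n$, with the following property. If $r>0$ and if $(P_N)$, $(S_N)$ are
admissible sequences of scalar operators of degree at most $N$, then, for
large $N$,
$$
\norm{P_NS_N}_r\geq e^{-C_\eta\deg P_N-\eta N}\norm{P_N}_r\norm{S_N}_r .
$$
\end{proposition}

\begin{proof}
By rescaling $x$, we may assume $r=1$. We drop the index $N$, set $h=1/N$
and write symbols as polynomials in $z=(x,y)$, where $y=h\xi$. For
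$|\beta|=o(N)$ we have $\beta!\leq N^{|\beta|}\leq e^{o(N)}\beta!$. Hence,
for admissible sequences, $\norm\cdot_1$ agrees up to a factor $e^{o(N)}$
with the maximum of the symbol on the unit polydisc of $\C^{2n}$. Let
$z'=(x',y')$ and $z^0=(x^0,y^0)$ be points where this maximum is attained
for $P$ and $S$ respectively.

The symbol of $PS$ is $P(Z)S$, where $Z=(X,Y)$,
$$
X_j=x_j,\qquad Y_j=y_j+h\,\partial/\partial x_j,
$$
and the $X_j$ are written on the left. Fix $\kappa\geq\max(2,16/\eta)$ and
define $\mu$, $\mu'$ by
$$
\mu=\kappa N,\qquad 1/\mu'=h^2\mu+1/\mu .
$$
Let $\norm\cdot$ be the $L^2$ norm for the probability measure
proportional to
$$
\exp\Big(-\mu\sum|x_j-x_j^0|^2-\mu'\sum|y_j-y_j^0|^2\Big).
$$
On holomorphic polynomials, the adjoints of $X_j$ and $Y_j$ are
$$
X_j^*=\overline{x^0_j}+\frac1\mu\frac{\partial}{\partial x_j},\qquad
Y_j^*=\overline{y^0_j}+\frac1{\mu'}\frac{\partial}{\partial y_j}
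+h\mu(x_j-x_j^0).
$$
Our choice of $\mu'$ gives $[Z_i^*,Z_j]=\delta_{ij}/\mu$ for
$1\leq i,j\leq2n$. Thus $F\mapsto\mu[F,Z_i]$ and $G\mapsto\mu[Z_i^*,G]$
are the partial derivatives on the algebras generated by the $Z_j^*$ and
by the $Z_j$ respectively. For $F$ in the first and $G$ in the second, we
have
$$
FG=\sum_\gamma\frac{\mu^{-|\gamma|}}{\gamma!}\,G^{(\gamma)}F^{(\gamma)} .
$$
Indeed, this is clear for $F=Z_i^*$, and by Leibniz' rule it passes from
$F_1$ and $F_2$ to $F_1F_2$. Taking $G=P(Z)$ and $F=G^*$, we obtain
\begin{equation}\label{eq:treves}
\norm{P(Z)S}^2=\sum_\gamma\frac{\mu^{-|\gamma|}}{\gamma!}
\norm{P^{(\gamma)}(Z)^*S}^2 .
\end{equation}

Define polynomials $U_\gamma(z)$ by the generating function
$$
\sum_\gamma U_\gamma w^\gamma
=\exp\big(s\cdot(x'-x)+t\cdot(y'-y)+h\,s\cdot t\big),\qquad w=(s,t).
$$
Then $\sum_\gamma P^{(\gamma)}(Z)U_\gamma$ is the constant $P(z')$. This
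is immediate for the symbol $e^{w\cdot z}$, and follows for monomials by
expanding in $w$. Since $\langle S,1\rangle=S(z^0)$, \eqref{eq:treves} and
the Cauchy--Schwarz inequality give
$$
|P(z')S(z^0)|\leq\norm{P(Z)S}\,
\Big(\sum_{|\gamma|\leq g}\mu^{|\gamma|}\gamma!\,\norm{U_\gamma}^2
\Big)^{1/2},\qquad g=\deg P+\ord P+1 .
$$

We estimate both factors. For large $N$ we have $g\leq2N$, so that for
$|w|\leq g$ the generating function has norm at most $e^{Cg}$, with $C$
depending only on $n$ and $\kappa$. Cauchy's inequalities give
$\norm{U_\gamma}\leq e^{Cg}g^{-|\gamma|}$. As $\gamma!\leq g^{|\gamma|}$,
the sum is at most $(g+1)^{2n}e^{2Cg}(\kappa N/g)^g$. Since
$(\eta N/g)^g\leq e^{\eta N}$, its square root is at most
$\exp(C_\eta\deg P+\eta N/2+o(N))$.

The symbol of $PS$ has degree at most $2N$ in $x$ and $m=o(N)$ in $y$. It
is therefore bounded everywhere by its maximum on the unit polydisc times
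$$
\exp(2N|x-x^0|+m|y-y^0|)\leq
\exp\Big(\frac\mu4|x-x^0|^2+\frac{\mu'}4|y-y^0|^2
+\frac{4N^2}\mu+\frac{m^2}{\mu'}\Big).
$$
Hence $\norm{P(Z)S}\leq e^{\eta N/4+o(N)}\norm{PS}_1$, and the conclusion
follows.
\end{proof}

By reindexing, we see that for admissible sequences of degree at most
$BN$, the loss is at most $e^{CN}$, where $C$ depends only on $n$ and $B$.

\begin{definition}
Let $L:V\to V'$ be a linear map of Hilbert spaces, with $V$ of finite
dimension. We denote by $\df(L,s)$ the least codimension of a subspace of
$V$ on which $|Lu|\geq s|u|$. This is the number of singular values of $L$
which are less than $s$. We write $\df_r$ when the norms are $|\cdot|_r$.
\end{definition}

\begin{remark}\label{rem:svd}
The singular value decomposition gives $S:V'\to V$, of norm at most $1/s$,
such that $1-SL$ is an orthogonal projection of rank $\df(L,s)$. If
$\dim V'=\dim V$, the same holds for $1-LS$. For a finite-dimensional
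subspace $Z\subset V'$, the space $Z'=SZ+\im(1-SL)$ has dimension at most
$\dim Z+\df(L,s)$, and
$$
\dist(v,Z'\otimes l^2)\leq s^{-1}\dist(Lv,Z\otimes l^2)
\qquad(v\in V\otimes l^2).
$$
\end{remark}

\begin{corollary}\label{cor:singular}
Let $(P_N)$ be an admissible sequence of non-zero scalar operators of
degree at most $N$, and let $\eta>0$. Then the maps $P_N:V_N\to O_r$
satisfy
$$
\df_r\big(P_N|_{V_N},\,e^{-C_\eta\deg P_N-2\eta N}\norm{P_N}_r\big)=o(N^n).
$$
\end{corollary}

\begin{proof}
Assume $r=1$. Choose integers $M=o(N)$ tending to infinity with
$\ord P_N=o(M)$, and set $M'=M+\ord P_N$. For an operator $R$ of order at
most $M'$ and degree at most $2N$, set $JR=(Rx^\gamma)_{|\gamma|\leq M'}$.
The coefficient of $\partial^\beta/\beta!$ in $R$ is
$\sum_{\gamma\leq\beta}\binom\beta\gamma(-x)^{\beta-\gamma}Rx^\gamma$.
Hence $|JR|_1$ and $\norm R_1$ agree up to a factor $e^{o(N)}$.

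Let $S$ range over the operators of order at most $M$ and degree at most
$N-M'$. The vectors $JS$ form a subspace of $V_N^{\oplus\nu_{M'}}$ of
dimension $\nu_M\nu_{N-M'}$, and $P_NJS=J(P_NS)$. Applying
Proposition~\ref{prp:product} to the worst $S$ for each $N$, we see that
on this subspace $P_N^{\oplus\nu_{M'}}$ is bounded below by the number in
the statement. So at least $\nu_M\nu_{N-M'}/\nu_{M'}=\nu_N-o(N^n)$
singular values of $P_N|_{V_N}$ are not less than this number.
\end{proof}

We shall also need the usual dimension count behind the Ore property of
the Weyl algebra.

\begin{lemma}\label{lem:ore}
For any $q\geq0$ there is an integer $k_q\geq1$ with the following
property. If $\Psi$ is a $(q+1)\times q$ matrix over the Weyl algebra, of
degree at most $d$ and order at most $m$, there is a non-zero row $T$, of
degree at most $k_qd$ and order at most $k_qm$, such that $T\Psi=0$.
\end{lemma}

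\begin{proof}
There are $(q+1)\nu_{kd}\nu_{km}$ unknowns and
$q\,\nu_{(k+1)d}\nu_{(k+1)m}$ linear equations. It suffices to choose
$k=k_q$ such that $q(1+1/k)^{2n}<q+1$.
\end{proof}

\section{An alternative for Schur complements}

\begin{definition}
Let $\Phi$ be a $q\times q$ matrix over $A$. We say that $\Phi$ is
\emph{coercive} if there is a constant $C$ such that, for every
sufficiently small $r$ and every admissible sequence of rows $(T_N)$ with
$\deg T_N\leq N$, we have for large $N$
$$
\norm{T_N\Phi}_r\geq e^{-CN}\norm{T_N}_r .
$$
We say that $\Phi$ is \emph{regular} if it is coercive and if, for every
$\eta>0$ and every $r$ less than some $r(\eta)>0$, we have for large $N$
$$
\df_r(\Phi|_{V_N^q},e^{-\eta N})\leq\eta N^n .
$$
The empty matrix is regular by convention.
\end{definition}

It is essential that $C$ does not depend on $r$. We first show that the
last estimate improves itself: it holds at a fixed radius, and uniformly
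in the frequency. We write $\Phi[N]$ for the endomorphism $\pi_N\Phi$ of
$V_N^q$.

\begin{lemma}\label{lem:radius}
Let $\Phi$ be regular. There is $r_0>0$ such that, for all $r\leq r_0$ and
$\eta>0$, we have for large $N$ and all $a\in\C^n$ with $|a|\leq N$
$$
\df_r(\Phi^a[N],e^{-\eta N})\leq\eta N^n .
$$
\end{lemma}

\begin{proof}
Take $r_0$ such that Lemma~\ref{lem:basic} applies to $\Phi$, and fix
$r\leq r_0$ and a small $\delta>0$. Choose $r'\leq r$ with
$nr'\leq\delta$, so small that the following holds for large $N$ and
$|a|\leq N$:
\begin{itemize}
\item[(i)] $|\Phi v|_{r'}\geq e^{-\delta N}|v|_{r'}$ on a subspace
$V'\subset V_{2N}^q$ of codimension at most $\delta N^n$;
\item[(ii)] $e_N=\pi_Ne^{a\cdot x}$ differs from $e^{a\cdot x}$ by at most
$e^{-3N}$ for $|x|\leq2r'$;
\item[(iii)] $\norm{\Phi-\Phi_N}_{r'}\leq e^{-3N}$ for some $\Phi_N$ of
degree at most $\delta N$.
\end{itemize}
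Let $u$ have degree at most $(1-\delta)N$ and satisfy $e_Nu\in V'$. On the
torus of radius $r'$, $|e^{\pm a\cdot x}|\leq e^{\delta N}$. So (i) and
(ii) give $|\Phi^au|_{r'}\geq\frac13e^{-3\delta N}|u|_{r'}$. By (iii),
$(1-\pi_N)\Phi^au=(1-\pi_N)(\Phi-\Phi_N)^au$ has norm at most
$e^{-2N}|u|_{r'}$.

Set $\Psi=(\Phi^{(N)})^a[N]$, with $\Phi^{(N)}$ as in
Lemma~\ref{lem:basic}(d). For both radii, $\Psi-\Phi^a[N]$ has norm
$O(e^{-2N})$. We have thus shown that
$$
\df_{r'}(\Psi,e^{-4\delta N})\leq C\delta N^n,
$$
where $C$ depends only on $n$ and $q$. Set
$k=q\nu_N-\lceil C\delta N^n\rceil$; we may assume $k\geq q\nu_N/2$. The
$k$-th exterior power of $\Psi$ has norm at least $e^{-4\delta Nk}$. So,
in the orthonormal basis of monomials $(x/r')^\gamma$, some $k\times k$
minor of $\Psi$ has modulus at least $4^{-k}e^{-4\delta Nk}$.

When we pass to the basis $(x/r)^\gamma$, this minor is multiplied by
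$(r/r')^{l}$, where $l$ is the total degree of its rows minus that of its
columns. Since $\Psi$ lowers degrees by at most $m_N$ and the minor is not
zero, $l\geq-km_N$. As $m_N=o(N)$, the product of the $k$ largest singular
values of $\Psi$ for the radius $r$ is at least $e^{-5\delta Nk}$ for
large $N$. Each of them is at most $e^{\delta N}$ by
Lemma~\ref{lem:basic}(d). Therefore at most $6\sqrt\delta\,k$ of them are
less than $e^{-\sqrt\delta N}$. Since $\delta$ is arbitrary, the lemma
follows.
\end{proof}

\begin{proposition}\label{prp:bijective}
A regular $q\times q$ matrix $\Phi$ acts bijectively on $\Qb^q$.
\end{proposition}

\begin{proof}
Note first that for $g\in Q$ and $K>0$, we have for every sufficiently
small $r$ and for large $N$
\begin{equation}\label{eq:trunc}
|g_a|_{2r}\leq e^N,\qquad|g_a-\pi_Ng_a|_{2r}\leq e^{-KN}\qquad(|a|\leq N).
\end{equation}

(1) Assume that $g\in Q^q$ and that $\Phi g$ is small. For small $r$ and
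$|a|\leq N$, $\Phi\pi_Ng_a$ is within $O(e^{-3N})$ of $Z_N\otimes l^2$,
where $\dim Z_N=o(N^n)$. Lemma~\ref{lem:radius} gives
$\df_r(\Phi|_{V_N^q},e^{-N})=o(N^n)$. By Remark~\ref{rem:svd} and
\eqref{eq:trunc}, $g$ is small. This proves injectivity.

(2) Let $g\in Q^q$ satisfy its defining bound at a radius $\rho\leq1/n$,
and fix $r\leq\min(r_0,e^{-8}\rho)$. We first construct approximate
inverses. Let $0<\eta<1/10$. We claim that, for large $M$ and $|b|\leq M$,
there are linear maps $S,\Pi:V_M^q\to O_r^q$ such that
\begin{equation}\label{eq:parametrix}
\begin{gathered}
\norm S\leq e^{\eta M},\qquad\norm\Pi\leq1,\qquad\rk\Pi\leq\eta M^n,\\
|(\Phi^bS-1+\Pi)u|_{r/2}\leq e^{-M/\eta}|u|_r .
\end{gathered}
\end{equation}
To see this, set $l=\lceil4/\eta\rceil$ and $N=lM$.
Lemma~\ref{lem:radius}, applied with $\eta/l^n$, and Remark~\ref{rem:svd}
give $S$ and $\Pi$ on $V_N^q$ with the first three properties and with
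$\pi_N\Phi^bS=1-\Pi$. Moreover,
$$
|(1-\pi_N)\Phi^bSu|_{r/2}\leq2^{-N}|\Phi^bSu|_r
\leq2^{-N}e^{\eta M+o(N)}|u|_r\leq e^{-N/4}|u|_r .
$$

Hence there are numbers $\eta_k\to0$ and, for $k\geq k_0$ and
$|b|\leq2^k$, maps $S_{k,b}$, $\Pi_{k,b}$ satisfying
\eqref{eq:parametrix} with $M=2^k$ and $\eta=\eta_k$. Choose a subset
$B_k$ of the polydisc $|b|\leq2^k$, containing $0$ and having at most
$\eta_k^{-1/2}$ elements, such that each point of the polydisc is within
$o(2^k)$ of $B_k$.

For a lattice point $a$, let $k(a)$ be the least $k\geq k_0$ with
$|a|\leq2^k$. We write
$$
g_a=\sum_{k\geq k(a)}e^{b_{a,k}\cdot x}u_{a,k},\qquad
b_{a,k}\in B_k,\quad u_{a,k}\in V_{2^k}^q\otimes l^2,
$$
as follows. For $k=k(a)$, let $b_{a,k}$ be a point of $B_k$ nearest to $a$
and set $u_{a,k}=\pi_{2^k}(e^{-b_{a,k}\cdot x}g_a)$. Then
$|u_{a,k}|_\rho\leq e^{o(|a|)}$. The remainder has only terms of degree
greater than $2^{k(a)}$, and its norm at the radius $\rho$ is
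$O(\exp2^{k(a)+1})$. For $k>k(a)$, set $b_{a,k}=0$ and let $u_{a,k}$ be
the part of this remainder with degrees in $]2^{k-1},2^k]$. Our choice of
$r$ gives $|u_{a,k}|_r=O(e^{-3\cdot2^k})$. These bounds show that
$$
f_a=\sum_{k\geq k(a)}e^{b_{a,k}\cdot x}S_{k,b_{a,k}}u_{a,k}
$$
defines an element $f$ of $Q^q$.

It remains to see that $\Phi f-g$ is small. Setting
$G_{k,b}=\Phi^bS_{k,b}-1$, we have
$$
(\Phi f-g)_a=\sum_{k\geq k(a)}e^{b_{a,k}\cdot x}G_{k,b_{a,k}}u_{a,k}.
$$
Let $N$ be large and $|a|\leq N$, and use the norm $|\cdot|_{r/2}$. The
terms with $2^k>2N$ have $k>k(a)$, and their sum is $O(e^{-6N})$. A term
with $5\eta_kN\leq2^k\leq2N$ is, by \eqref{eq:parametrix}, within
$O(e^{-2N})$ of $e^{b\cdot x}\im\Pi_{k,b}\otimes l^2$ for some $b\in B_k$.
A term with $2^k<5\eta_kN$ lies in $e^{b\cdot x}\im G_{k,b}\otimes l^2$
for some $b\in B_k$. The sum of all the images so obtained does not depend
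on $a$, and its dimension is at most
$$
\sum_{2^k\leq2N}\eta_k^{1/2}2^{kn}
+C\sum_{2^k<5\eta_kN}\eta_k^{-1/2}2^{kn}.
$$
The first sum is $o(N^n)$. In the second,
$\eta_k^{-1/2}\leq(5N/2^k)^{1/2}$ and the largest $2^k$ is $o(N)$, so it
is $o(N^n)$ too. This proves surjectivity.
\end{proof}

\begin{theorem}\label{thm:alternative}
Let
$$
\Phi=\begin{pmatrix}\Phi_0&\Phi_1\\ \Phi_2&\Phi_3\end{pmatrix}
$$
be a square matrix of size $q+1$ over $A$, where $\Phi_0$ is regular of
size $q\geq0$.
\begin{itemize}
\item[(a)] If $\Phi$ is coercive, it is regular.
\item[(b)] If $\Phi$ is not coercive, then
$\Phi_3-\Phi_2\Phi_0^{-1}\Phi_1$ is zero on $\Qb$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $K>0$. For every sufficiently small $r$, Lemma~\ref{lem:basic}(e) and
Lemma~\ref{lem:ore} give admissible sequences of matrices $\Phi_N$ and of
rows $T_N=(T_N',t_N)$, defined for all large $N$ and of degree at most
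$N$, such that
\begin{equation}\label{eq:elim}
\norm{\Phi-\Phi_N}_r^+\leq e^{-3KN},\qquad\norm{T_N}_r=1,\qquad
T_N\Phi_N=(0,\sigma_N).
\end{equation}
Here $t_N$ and $\sigma_N$ are scalar. We omit $r$ from the norms when no
confusion can arise.

(a) Let $C$ be a coercivity constant for $\Phi$ and let $0<\eta<1/6$.
Choose $0<\epsilon<1/4$ with $(2C_\eta+C)\epsilon<\eta$, take
$K\geq\max(C,1/\epsilon)$ and let $r$ be sufficiently small. Set
$d=\lceil\epsilon N\rceil$. Coercivity and \eqref{eq:elim} give
$\norm{\sigma_d}\geq\frac12e^{-Cd}$, and $\deg\sigma_d\leq2d$. By
Corollary~\ref{cor:singular} and the regularity of $\Phi_0$, there is a
subspace of $V_N^q\oplus V_N$, of codimension at most $2\eta N^n$, whose
elements $u=(u',u'')$ satisfy
$$
|\sigma_du''|\geq e^{-3\eta N}|u''|,\qquad|\Phi_0u'|\geq e^{-\eta N}|u'| .
$$
On the other hand, Lemma~\ref{lem:basic} gives
\begin{align*}
|\sigma_du''|&=|T_d\Phi_du|\leq e^{o(N)}(|\Phi u|+e^{-N}|u|),\\
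|\Phi_0u'|&\leq|\Phi u|+e^{o(N)}|u''| .
\end{align*}
Hence $|u|\leq e^{5\eta N}(|\Phi u|+e^{-N}|u|)$, and
$|\Phi u|\geq e^{-6\eta N}|u|$ on this subspace for large $N$. So $\Phi$
is regular.

(b) In what follows, the constants $D_1,D_2,\dots$ depend only on $n$, $q$
and the coercivity constant of $\Phi_0$. They do not depend on $K$ or $r$,
so we may take $K$ large compared with all of them. Since $\Phi$ is not
coercive, there are arbitrarily small $r$ for which some admissible
sequence of rows $U_N$, of degree at most $N$ and norm $1$, satisfies
$\norm{U_N\Phi}\leq e^{-KN}$. We work with such an $r$. This gives
information for infinitely many $N$ only, and the main point is to extend
it to all large $N$.

\emph{Step 1.} Let $W_N=(W'_N,w_N)$ be an admissible sequence of rows of
degree at most $BN$ and norm at most $e^{o(N)}$. Let $\delta_N$ be the
norm of the row formed by the first $q$ entries of $W_N\Phi_N$. By
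Lemma~\ref{lem:basic}(b) and the coercivity of $\Phi_0$,
\begin{equation}\label{eq:step1}
\norm{W_N'}\leq e^{D_1BN}\big(\norm{w_N}+\delta_N+e^{-3KN}\big)
\end{equation}
for large $N$, if $B$ is a positive integer. Applying this to $T_N$, we
get $\norm{t_N}\geq e^{-D_2N}$.

\emph{Step 2.} Let $U_N=(U'_N,u_N)$ be an admissible sequence of rows of
degree at most $4N$ and norm $1$, such that
$\norm{U_N\Phi}\leq e^{-2KN}$. We claim that $\norm{T_N\Phi}\leq e^{-KN}$
for all large $N$ in its index set.

By \eqref{eq:step1}, $\norm{u_N}\geq e^{-D_3N}$. Lemma~\ref{lem:ore} gives
admissible scalar sequences $v_N$, $v'_N$ of degree at most $4k_1N$ such
that
$$
v_Nt_N=v_N'u_N,\qquad\norm{v_N}+\norm{v'_N}=1 .
$$
If $\norm{v'_N}\geq1/2$, Proposition~\ref{prp:product} bounds
$\norm{v'_Nu_N}$ from below, while
$\norm{v_Nt_N}\leq e^{o(N)}\norm{v_N}$. So in any case
$\norm{v_N}\geq e^{-D_4N}$. The row $W_N=v_NT_N-v'_NU_N$ has last entry
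zero, and
$$
W_N\Phi_N=(0,v_N\sigma_N)-v'_NU_N\Phi_N,\qquad
\norm{v'_NU_N\Phi_N}\leq e^{-2KN+o(N)}.
$$
By \eqref{eq:step1}, $\norm{W_N}\leq e^{(D_5-2K)N}$. The same identity now
gives $\norm{v_N\sigma_N}\leq e^{(D_6-2K)N}$, and
Proposition~\ref{prp:product} gives $\norm{\sigma_N}\leq e^{(D_7-2K)N}$.
The claim follows from \eqref{eq:elim}, since $K>D_7$.

\emph{Step 3.} Let $\Omega$ be the set of $N$ such that
$\norm{T_N\Phi}\leq e^{-KN}$. Take the sequence provided by the failure of
coercivity, and assign its term of index $N'$ to $N=\lfloor N'/2\rfloor$.
Step~2 shows that $\Omega$ is infinite. Step~2 also shows that there is
$N_0$ such that
$$
N\geq N_0\ \text{ and }\ \Omega\cap[2N,4N]\neq\emptyset
\quad\Longrightarrow\quad N\in\Omega ;
$$
otherwise we could apply it to a sequence $U_N=T_{N'}$ with
$N\notin\Omega$ and $N'\in\Omega\cap[2N,4N]$. Now let $N\geq N_0$. Since
$\Omega$ is infinite, it meets $[2^{j+1}N,2^{j+2}N]$ for some $j\geq0$.
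Hence it contains $2^jN,2^{j-1}N,\dots,N$ in turn. Thus
$\norm{T_N\Phi}\leq e^{-KN}$ for all $N\geq N_0$.

\emph{Step 4.} Let $g\in Q^{q+1}$ and assume that $\Phi g=(f',f'')$, with
$f'\in Q^q_s$. We have to show that $f''$ is small. We may choose our $r$
so small that \eqref{eq:trunc} holds for $g$ and $f''$, and that $f'$ is
small at the radius $2r$. For $|a|\leq N$, the identity
$$
t_N\pi_Nf''_a=(T_N\Phi)g_a-T'_Nf'_a-t_N(1-\pi_N)f''_a
$$
and Lemma~\ref{lem:basic}(a) show that $t_N\pi_Nf_a''$ is within
$O(e^{(1-K)N})$ of $Z_N\otimes l^2$ for the norm $|\cdot|_r$, where $Z_N$
does not depend on $a$ and has dimension $o(N^n)$. By Step~1 and
Corollary~\ref{cor:singular}, $\df_r(t_N|_{V_N},e^{-D_8N})=o(N^n)$. Since
$K>D_8+2$, Remark~\ref{rem:svd} and \eqref{eq:trunc} show that $f''$ is
small.
\end{proof}

\begin{corollary}\label{cor:scalar}
Every non-zero $P\in A$ is regular.
\end{corollary}

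\begin{proof}
Take $P_N$ as in Lemma~\ref{lem:basic}(e) with $\epsilon=1$, so that
$\norm{P_N}_r\to\norm P_r>0$. For admissible $T_N$ of degree at most $N$,
Proposition~\ref{prp:product} gives
$\norm{T_NP_N}_r\geq e^{-CN}\norm{T_N}_r$ for large $N$, with $C$
depending only on $n$. Taking $K>C$, we see that $P$ is coercive. We
conclude by Theorem~\ref{thm:alternative}(a) with $q=0$.
\end{proof}

\section{Structure theorem}

\begin{definition}
We denote by $\F$ the set of $\C$-linear endomorphisms of $\Qb$ of the
form $U\Phi^{-1}V$, where $U$ is a row, $V$ is a column and $\Phi$ is a
square matrix over $A$ which acts bijectively on the corresponding power
of $\Qb$.
\end{definition}

\begin{proposition}\label{prp:division}
The set $\F$ is a division ring, and $A\to\F$ is an injective ring
epimorphism.
\end{proposition}

\begin{proof}
Block diagonal matrices show that $\F$ is stable under sums. It is stable
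under products because $\Phi^{-1}VU'\Phi'^{-1}$ is a block of the inverse
of $\left(\begin{smallmatrix}\Phi&-VU'\\0&\Phi'\end{smallmatrix}\right)$.
It contains the image of $A$, and $A\to\F$ is injective by
Corollary~\ref{cor:scalar} and Proposition~\ref{prp:bijective}. It is an
epimorphism because a ring homomorphism defined on $\F$ is determined by
its restriction to $A$.

A square matrix $\Phi$ which acts bijectively is regular. Indeed, choose a
regular square submatrix of maximal size. By
Theorem~\ref{thm:alternative}, all the entries of its Schur complement in
$\Phi$ vanish on $\Qb$. This Schur complement is bijective and
$\Qb\neq0$, so the submatrix is the whole of $\Phi$.

Now let $U\Phi^{-1}V\neq0$. It is the Schur complement of the regular
matrix $\Phi$ in
$\left(\begin{smallmatrix}\Phi&V\\-U&0\end{smallmatrix}\right)$. By
Theorem~\ref{thm:alternative} this matrix is regular, hence bijective. The
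last diagonal entry of its inverse belongs to $\F$ and is the inverse of
$U\Phi^{-1}V$.
\end{proof}

As for any ring epimorphism, $\F\otimes_A\F\simeq\F$, and $A$-linear maps
between $\F$-vector spaces are $\F$-linear. We denote by $\mathcal L$ the
smallest triangulated subcategory of the derived category $D(A)$ which
contains the modules $E(b)$ and is stable under direct sums. It is stable
under direct summands and contains the directed unions of modules which
belong to it.

\begin{theorem}\label{thm:fractions}
The division ring $\F$ has the following properties.
\begin{itemize}
\item[(a)] We have $\F\ltens\F\simeq\F$, and $\F/A$ belongs to
$\mathcal L$.
\item[(b)] The modules $\F$, $Q$ and $A(H)$ have flat dimension at most
$n+1$.
\item[(c)] A ring homomorphism $A\to R$ which inverts $p(\partial_1)$ for
every non-zero infra-exponential $p$ extends uniquely to $\F$.
\end{itemize}
In particular, any division ring generated by a copy of $A$ is isomorphic
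to $\F$, and $\F$ does not depend on the coordinates.
\end{theorem}

\begin{proof}
Since $p(\partial_1)$ is invertible in $\F$, Proposition~\ref{prp:interp}
gives $\F\ltens E(b)=0$. In particular, there is no non-zero morphism from
$E(b)$ to an $\F$-vector space. So the submodules of $Q$ which are
isomorphic to some $E(b)$ lie in $Q_s$. They are cyclic, hence
Proposition~\ref{prp:small} shows that they form a directed family with
union $Q_s$. Therefore $Q_s$ belongs to $\mathcal L$, has flat dimension
at most $n$, satisfies $\F\ltens Q_s=0$, and is preserved by every
endomorphism of $Q$.

Let $L^\cdot$ be the resolution of $A$ given by
Proposition~\ref{prp:dolbeault}. By the last property, we have an exact
sequence of complexes
$$
0\to L_s^\cdot\to L^\cdot\to\overline L{}^\cdot\to0,
$$
where the terms of $L_s^\cdot$ are finite sums of direct summands of $Q_s$
and $\overline L{}^\cdot$ is a complex of $\F$-vector spaces. We may write
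$\overline L{}^\cdot\simeq\bigoplus_j\F^{(I_j)}[-j]$. Applying
$\F\ltens\cdot$, we get
$$
\F\simeq\F\ltens\overline L{}^\cdot\simeq
\bigoplus_j(\F\ltens\F)^{(I_j)}[-j]
$$
in $D(\F)$. The cohomology of the left hand side has total dimension one,
and $H^0(\F\ltens\F)=\F$. Hence $\F\ltens\F\simeq\F$ and
$\overline L{}^\cdot\simeq\F$. The morphism $A\to\overline L{}^\cdot$ is
not zero, so up to an automorphism of the module $\F$ it is the inclusion.
Thus $\F/A\simeq L_s^\cdot[1]$, which proves (a).

The complex $L^\cdot_s$ lies in degrees $0,\dots,n$ and its terms have
flat dimension at most $n$. So $\F/A$ and $\F$ have flat dimension at most
$n+1$. The same bound follows for the $\F$-vector space $\Qb$, then for
$Q$, and finally for $A(H)$ by Proposition~\ref{prp:dolbeault}.

In the situation of (c), we have $R\ltens E(b)=0$. By (a),
$R\to R\otimes_A\F$ is an isomorphism of left $R$-modules. The right
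action of $\F$ on this free module of rank one gives the required
homomorphism $\F\to R$. It is unique because $A\to\F$ is an epimorphism.
\end{proof}

\begin{definition}
The \emph{ranks} of a perfect complex $M$ of $A$-modules are the integers
$r_j(M)=\dim_\F H^j(\F\ltens M)$. We say that $M$ has \emph{rank zero} if
they all vanish.
\end{definition}

We use the following result of Neeman \cite[Theorem~2.1]{Neeman}. Let
$\mathcal L$ be generated, as above, by a set of perfect complexes. Then
the perfect complexes in $\mathcal L$ form the smallest triangulated
subcategory $\mathcal S$ which contains this set and is stable under
direct summands. Moreover, $D_{pf}(A)/\mathcal S\to D(A)/\mathcal L$ is
fully faithful, where $D_{pf}$ denotes the category of perfect complexes.

\begin{theorem}\label{thm:structure}
Let $M$ be a perfect complex of $A$-modules.
\begin{itemize}
\item[(a)] The complex $M$ has rank zero if and only if there is a
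non-zero infra-exponential $p$, of the kind constructed in
Proposition~\ref{prp:interp}, such that $M$ is a direct summand of a
complex obtained from shifts of $M_p$ by finitely many cones.
\item[(b)] The quotient of $D_{pf}(A)$ by the complexes of rank zero is
equivalent to $D_{pf}(\F)$. In particular, $M$ is isomorphic to
$\bigoplus_jA^{r_j(M)}[-j]$ in this quotient.
\end{itemize}
\end{theorem}

\begin{proof}
For any complex $M'$, the cone of $M'\to\F\ltens M'$ is
$(\F/A)\ltens M'$. It belongs to $\mathcal L$, because this is true for
$M'=A$ and the functor commutes with cones and direct sums. Hence
$\mathcal L$ is exactly the kernel of $\F\ltens\cdot$. Since
$\F\ltens\F\simeq\F$, this functor identifies $D(A)/\mathcal L$ with
$D(\F)$.

By Neeman's theorem, a perfect complex of rank zero is a direct summand of
a complex built by shifts and cones from finitely many modules $E(b)$. The
disjoint union of the corresponding families is sparse, so all these
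modules are direct summands of a single $M_p$. Conversely, $M_p$ has rank
zero. This proves (a). The functor in (b) is fully faithful by Neeman's
theorem. It is essentially surjective because $\F$ is a division ring.
\end{proof}

\begin{corollary}
Let $\M$ be a perfect complex of $\D_X^{\infty}$-modules whose stalk at
$x$ has rank zero, and choose coordinates at $x$. On a neighborhood of
$x$, $\M$ is a direct summand of a complex obtained by finitely many
shifts and cones from one system
$\D_X^{\infty}/\sum_j\D_X^{\infty}p(\partial_j)$. This applies in
particular to
\begin{itemize}
\item[(a)] $\D_X^{\infty}/\D_X^{\infty}P$, for any operator $P$ with
non-zero germ at $x$;
\item[(b)] $\D_X^{\infty}\otimes_{\D_X}\mathcal N$, for any coherent
$\D_X$-module $\mathcal N$ whose stalk at $x$ is a torsion module.
\end{itemize}
\end{corollary}

\begin{proof}
For perfect complexes, the stalk of $R\mathcal{H}om$ is the
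$\mathrm{RHom}$ of the stalks. So the finitely many morphisms and
identities involved in Theorem~\ref{thm:structure}(a) extend to a
neighborhood of $x$. In case (a), $P$ is invertible in $\F$ at all points
near $x$, so the module is resolved by a complex with two terms, of rank
zero. In case (b), the module is perfect because $\mathcal N$ is perfect
and $\D_X^{\infty}$ is flat over $\D_X$. The map $\D_{X,x}\to\F$ factors
through the classical division ring of fractions of $\D_{X,x}$, which is
flat and kills $\mathcal N_x$.
\end{proof}

\section{Syzygy theorem}

\begin{proposition}\label{prp:koszul}
Any finitely generated left ideal $I$ of $A$ has a resolution of length
$2n$ by finite direct sums of directed unions of modules $A(H)$.
\end{proposition}

\begin{proof}
Call a subset of $A$ bounded if it satisfies \eqref{eq:A} with common
$\rho$ and $C_\epsilon$. By \eqref{eq:leibniz}, a product of two bounded
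sets is bounded. Let $\theta$ range over the positive sequences such that
$\theta_0=1$ and $\theta_k^{1/k}$ decreases to $0$; they satisfy
$\theta_{k+l}\leq\theta_k\theta_l$. The ring $A$ is the directed union of
the Hilbert spaces defined by
$\sum|c_{\alpha\beta}|^2r^{2|\alpha|}\theta_{|\beta|}^{-2}<\infty$, and a
set is bounded if and only if it is bounded in one of them.

Choose a surjection $A^q\to I$. Its kernel meets the $q$-th power of each
of these spaces in a closed subspace. Hence $I$ is a directed union of
Hilbert spaces $H$, with the quotient norms, and a bounded subset of $A$
maps each of them equicontinuously into another one. Let $A(I)$ be the
union of the modules $A(H)$. Its elements are the series
$\sum x^\alpha\xi^\beta v_{\alpha\beta}$ such that, for some $H$, $r$ and
$\theta$,
$$
|v_{\alpha\beta}|_H\leq
Cr^{-|\alpha|}\theta_{\beta_1}\cdots\theta_{\beta_n}/\beta! .
$$

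For $u\in\{\partial_1,\dots,\partial_n,x_1,\dots,x_n\}$, let $d_u$ be the
endomorphism of $A(I)$ given by the right multiplication by $u$ on
symbols, minus the action of $u$ on the values:
$$
d_u(P\otimes v)=Pu\otimes v-P\otimes uv .
$$
These maps are $A$-linear. They commute, because the commutators of the
two actions are opposite scalars. We claim that they form a regular
sequence, in the order given, with quotient $I$.

The map $d_{\partial_j}$ is $z-u$, where $z=\xi_j$ and $u=\partial_j$ acts
on the values. Once the variables $\xi$ have been eliminated, $d_{x_j}$
induces $z-u$, where $z=x_j$ and $u=x_j$ acts on the values. At each stage
we use the division formula
$$
\sum_kz^kv_k=(z-u)\sum_iz^i\Big(\sum_lu^lv_{i+l+1}\Big)+\sum_ku^kv_k .
$$
The sets $\{2^l\theta_l\partial_j^l/l!\}_l$ and $\{(2/r)^lx_j^l\}_l$ are
bounded in $A$. So the sums over $l$ and $k$ on the right converge in a
larger $H$, and the quotient and the remainder satisfy bounds of the
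required type. Applied to a series $(z-u)G$, the formula gives the
quotient $G$ and the remainder $0$, by telescoping. Hence $z-u$ is
injective, and its cokernel is the space of series independent of $z$.

In the end, $v\mapsto1\otimes v$ is a bijection from $I$ to the quotient
of $A(I)$ by the images of the $d_u$. It is $A$-linear, since the final
remainder of $P\otimes v$ is $Pv$. The Koszul complex of the $d_u$ is the
required resolution.
\end{proof}

For the lower bound we need the dual of $E(b)$. Let $\O_0$ be the module
of germs of holomorphic functions. Its Koszul resolution and the
transposition $P\mapsto{}^tP$ identify
$\Ext^n_A(\O_0,A)=A/\sum\partial_jA$ with $\O_0$, through
$P\mapsto{}^tP(1)$.

\begin{lemma}\label{lem:dual}
Let $b$ be sparse. The coordinate inclusions $\iota_i:\O_0\to E(b)$ induce
an isomorphism of vector spaces $\Ext^n_A(E(b),A)\simeq E(-b)$. A morphism
$E(b)\to E(b')$ given by a scalar matrix with finitely many non-zero
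entries in each column induces the transposed matrix.
\end{lemma}

\begin{proof}
The second assertion follows from the first. Passing to direct summands,
we may assume that $b=\Lambda$ as in Proposition~\ref{prp:interp}. Then
$\Ext^n_A(M_p,A)=A/\sum p(\partial_j)A$. By transposition and the same
proposition for $p(-\zeta)$, the map
$P\mapsto({}^tPe^{-\lambda\cdot x})_\lambda$ identifies this space with
$E(-\Lambda)$.

Fix $\lambda\in\Lambda$ and resolve $\O_0$, with generator
$e^{\lambda\cdot x}$, by the Koszul complex of the $\partial_j-\lambda_j$.
Right multiplication by $e^{\lambda\cdot x}$ compares this resolution with
the standard one, and shows that our identification
$A/\sum(\partial_j-\lambda_j)A\simeq\O_0$ is
$P\mapsto{}^tPe^{-\lambda\cdot x}$. The quotients
$p(\partial_j)/(\partial_j-\lambda_j)$ define a morphism from this Koszul
complex to that of $M_p$. It is the identity in top degree and it lifts
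$\prod_jp'(\lambda_j)\,\iota_\lambda$. So $\iota_\lambda$ induces
$P\mapsto\prod_jp'(\lambda_j)^{-1}\,{}^tPe^{-\lambda\cdot x}$. The scalar
factor and its inverse are bounded by $e^{o(|\lambda|)}$, and the lemma
follows.
\end{proof}

\begin{proposition}\label{prp:lower}
There is a perfect $A$-module of flat dimension $2n+1$.
\end{proposition}

\begin{proof}
For $k\geq1$, set $R_k=4^k$ and cut the cube $[R_k,2R_k]^n\subset\R^n$
into $k^n$ equal cubes. Let $b_\sigma$ be the center of a cell $\sigma$ of
the resulting cell complex. The centers of the $j$-dimensional cells, for
all $k$ together, form a sparse family $b^j$. Set $C_j=E(b^j)$. The
centers of incident cells are at distance $o(R_k)$, so the cellular
boundary makes $C_\cdot$ a complex of $A$-modules. Let $t$ be its
endomorphism which multiplies the $k$-th block by $e^{-R_k}$, and let $M$
be the cone of $t$. It lies in degrees $-n-1,\dots,0$. By
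Proposition~\ref{prp:interp}, it is isomorphic to a complex of finitely
generated projective modules in degrees $-2n-1,\dots,0$.

(1) \emph{The cohomology of $M$ is concentrated in degree $0$.} Define
$C_j^{q}$ like $C_j$, but with smooth $(0,q)$-forms $f_\sigma$ on a common
neighborhood of $0$, each derivative of $e^{-b_\sigma\cdot x}f_\sigma$
being bounded by $e^{o(R_k)}$. The Dolbeault lemma has a continuous linear
solution operator on smaller polydiscs. Applying it to
$e^{-b_\sigma\cdot x}f_\sigma$, we see that $C_j^\cdot$ is a resolution of
$C_j$. It thus suffices to show that each complex $C^q_\cdot$ has homology
only in degree $0$, and that $t$ is injective there. Indeed, $M$ is then
quasi-isomorphic to a complex of vector spaces in non-negative degrees.

For $s\in\{\pm1\}^n$, let $h_s$ be the standard contraction of the
augmented cellular complex of the $k$-th cube onto the corner which
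maximizes $s\cdot b$, obtained by sliding along the axes one after the
other. The chain $h_s\sigma$ is a signed sum of cells $\tau$ such that
$s_i(b_\tau-b_\sigma)_i\geq0$ for all $i$. Hence
$|e^{b_\sigma\cdot x}|\leq e^n|e^{b_\tau\cdot x}|$ on the set where
$s_i\operatorname{Re}x_i>-1/R_k$ for all $i$. Take a partition of unity
$(\varphi_{k,s})_s$ subordinate to these sets, each derivative of which
grows polynomially in $R_k$. The contraction $\sum_s\varphi_{k,s}h_s$
preserves our growth conditions. So $C^q_\cdot$ is exact in positive
degrees, and its homology in degree $0$ embeds, by the augmentation, in a
product over $k$ of spaces of forms. On this product $t$ is injective.

(2) \emph{We have $\Ext_A^{2n+1}(M,A)\neq0$.} By Lemma~\ref{lem:dual},
this group is the quotient of the space $E(-b^n)$ of $n$-cochains by
$tE(-b^n)$ and by the coboundaries of the elements of $E(-b^{n-1})$. Let
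$c_k$ be the center of the $k$-th cube and orient the $n$-cells
coherently. For an $n$-cochain $f$ and a small $\delta>0$, set
$$
\ell_k(f)=\int_{[-\delta,\delta]^n}e^{ic_k\cdot y-R_k\,y\cdot y}
\sum_\sigma f_\sigma(iy)\,dy,
$$
where $\sigma$ ranges over the $n$-cells of the $k$-th cube.

If $f\in tE(-b^n)$, then $|\ell_k(f)|\leq e^{-R_k+o(R_k)}$. If $f$ is the
coboundary of $f'$, the sum reduces to a signed sum of the $f'_\tau$, for
the cells $\tau$ in the boundary of the cube. For such a cell, some
coordinate of $c_k-b_\tau$, say the $j$-th, is $\pm R_k/2$. Keep the other
variables real and let $y_j=u+iv$, with $v$ of the same sign as this
coordinate. The corresponding term of the integrand is then bounded by
$$
\exp\big(-R_k(|v|/2+u^2-v^2)+o(R_k)\big).
$$
Replace the segment $[-\delta,\delta]$ by the three other sides of a
rectangle of height $\delta$ on that side. If $\delta$ is small enough for
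$f'$ and $\delta\leq1/4$, we obtain
$|\ell_k(f)|\leq e^{-\delta^2R_k+o(R_k)}$.

Now let $f$ be equal to $e^{-c_k\cdot x}$ on one $n$-cell containing $c_k$
for each $k$, and to $0$ on the other cells. Then $f\in E(-b^n)$, and
$\ell_k(f)\sim(\pi/R_k)^{n/2}$ for every $\delta$. So the class of $f$ is
not zero.

Thus $M$ is a module of projective dimension $2n+1$. As it has a
resolution by finitely generated projective modules, this is also its flat
dimension.
\end{proof}

\begin{theorem}\label{thm:syzygy}
Let $X$ be a complex manifold of dimension $n\geq1$. Then the sheaf of
rings $\D_X^{\infty}$ and its stalks have the same weak global dimension,
and
$$
2n+1\leq\wgld\D_X^{\infty}\leq3n+2 .
$$
\end{theorem}

\begin{proof}
Flatness is tested on stalks, and all the stalks are isomorphic to $A$. By
Proposition~\ref{prp:koszul} and Theorem~\ref{thm:fractions}(b), a
finitely generated left ideal $I$ has flat dimension at most $2n+(n+1)$.
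Hence $A/I$ has flat dimension at most $3n+2$. The weak global dimension
of a ring is the supremum of the flat dimensions of these cyclic modules,
which gives the upper bound. The lower bound is
Proposition~\ref{prp:lower}.
\end{proof}

\begin{remark}
The proof shows that the dimension would be exactly $2n+1$ if the modules
$A(H)$ were flat. We have not been able to decide whether they are.
\end{remark}

\begin{corollary}
Let $\M$ be a $\D_X^{\infty}$-module which has locally an exact sequence
$$
\mathcal P_{3n+3}\to\dots\to\mathcal P_0\to\M\to0
$$
with each $\mathcal P_j$ free of finite type. Then $\M$ is perfect. In
particular, it is recovered from its complex of holomorphic solutions with
values in ind-Banach spaces.
\end{corollary}

\begin{proof}
The cokernel of $\mathcal P_{3n+3}\to\mathcal P_{3n+2}$ is finitely
presented, and it is flat by Theorem~\ref{thm:syzygy}. It is therefore
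locally a direct summand of $\mathcal P_{3n+2}$, and $\M$ is perfect. The
last assertion is the reconstruction theorem of \cite[Section~7]{PS}.
\end{proof}

\end{document}
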